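\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section} \numberwithin{theorem}{section}

\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\Pf}{\mathbf P_{\mathrm{free}}}
\newcommand{\NN}{\mathcal N}
\newcommand{\ii}{\mathbf i}

\title[Multi-layer ASEP and the KPZ line ensemble]{Multi-layer ASEP and a stochastic PDE for the KPZ line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

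\begin{document}

\begin{abstract}
We find the weakly asymmetric scaling limit of the multi-layer ASEP of Bufetov and Matveev. At a fixed time all layers converge jointly to the KPZ line ensemble, which proves the conjectured convergence to the multi-layer stochastic heat equation of O'Connell and Warren. As a process in time the limit is a different object. It is the unique solution of the system $\partial_Tu_k=\frac12\partial_y^2u_k+u_k\xi_k-u_k^2/u_{k-1}$, in which the white noises $\xi_k$ are independent. In particular, the KPZ line ensemble can be constructed from a closed system of It\^o equations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

The Hall-Littlewood RSK algorithm of Bufetov and Matveev \cite{BM} places the asymmetric simple exclusion process (ASEP) on top of an infinite stack of interacting height functions, the multi-layer ASEP. The KPZ equation is also the top of a stack. This is the multi-layer stochastic heat equation of O'Connell and Warren \cite{OW}, whose state at a fixed time is the KPZ line ensemble of Corwin and Hammond \cite{CH}. Under weak asymmetry the top layer of the first stack converges to the top layer of the second \cite{BG}, \cite{ACQ}. It is conjectured in \cite[Section 4.8]{BM} that the one-point fluctuations of all layers converge.

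A related question concerns the continuum object itself. The evolution equations for the lower layers derived in \cite{OW} contain the second derivative of the logarithm of the preceding layer, and for white noise they are only formal. The rigorous dynamics of \cite{LW1}, \cite{LW2} goes through an equation in $k$ space variables for $k$ layers. One would like to have a well-posed system for the curves themselves.

We answer both questions. Our results are the following.

\begin{itemize}
\item At a fixed time, the multi-layer ASEP converges to the KPZ line ensemble, jointly in all layers and locally uniformly in space (Theorem \ref{thm:fixed}). This contains the conjecture of \cite{BM}.

\item The KPZ line ensemble is the fixed time law of a well-posed triangular system of stochastic heat equations driven by independent noises (Theorem \ref{thm:spde}).

\item As a space-time process, the multi-layer ASEP converges to the solution of this system (Theorem \ref{thm:main}). Its limit is therefore not the process of \cite{OW}, although the two have the same law at every fixed time.
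\end{itemize}

Section \ref{sec:HL} collects exact properties of the multi-layer ASEP. Section \ref{sec:fixed} treats the fixed time limit. Section \ref{sec:spde} studies the limiting equations and is independent of Sections \ref{sec:HL} and \ref{sec:fixed}. Section \ref{sec:dyn} proves the space-time convergence.

\subsection{The multi-layer ASEP at a fixed time}
\label{sec:model}

Fix $t\in(0,1)$. A state of the multi-layer ASEP is a sequence of paths $H_1\ge H_2\ge\dots$, where $H_k:\Z\to\Z$ has steps $\pm1$. We write $H_k(x;\tau)$ for the state at time $\tau$, and always use the step initial condition $H_k(x;0)=-|x|$. Put
$$
\si_k(x):=H_k(x)-\tfrac12\bigl(H_k(x-1)+H_k(x+1)\bigr),\qquad X_k(x):=t^{(H_k(x-1)-H_{k+1}(x-1))/2}.
$$
Layer $k$ has a \emph{peak}, a \emph{slope} or a \emph{valley} at $x$ if $\si_k(x)$ equals $1$, $0$ or $-1$, respectively. To \emph{flip} it means to replace $H_k(x)$ by $H_k(x)-2\si_k(x)$.

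Every site has independent Poisson clocks indexed by $r\in\Z_{\ge0}$, of rate $1$ for $r=0$ and of rate $1-t$ for each $r\ge1$. When clock $r$ rings at $x$, a \emph{carry} $c_0:=r$ is passed through the layers $k=1,2,\dots$ by the following rules. In them $\si_0:=0$, and $\si_k$, $X_k$ are evaluated at $x$ before the ring.
\begin{enumerate}[(R1)]
\item If $c_{k-1}\ge1$ or $\si_k=0$, then layer $k$ stays and $c_k:=c_{k-1}-\si_k$.
\item If $c_{k-1}=0$ and $\si_k=1$, then layer $k$ flips and $c_k:=0$.
\item If $c_{k-1}=0$ and $\si_k=-1$, then with probability $\mathsf p_k$ layer $k$ flips and $c_k:=0$. Otherwise it stays and $c_k:=1$. Here
$$
\mathsf p_k:=\begin{cases}
t&\text{if }\si_{k-1}=0,\\
1&\text{if }\si_{k-1}=-1,\\
0&\text{if }\si_{k-1}=1\text{ and layer $k-1$ stayed},\\
\frac{t(1-X_{k-1})}{1-tX_{k-1}}&\text{if }\si_{k-1}=1\text{ and layer $k-1$ flipped}.
\end{cases}
$$
\end{enumerate}
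The first $k$ layers form a Markov chain, on which the clocks $r\ge k$ have no effect, and $H_1$ is the height function of ASEP. In \cite{BM} the process is defined as a limit of the Hall-Littlewood RSK field, and the rates are listed for two layers. We derive (R1)--(R3) from that definition in Section \ref{sec:rsk}.

For $\eps>0$ set $t=e^{-2\sqrt\eps}$, $\NN:=(2\sqrt t\,\eps^2)^{-1}$, and
\begin{equation}
\label{eq:scaling}
h_k^\eps(T,\eps x):=\sqrt\eps\,H_k(x;\NN T)+(1-\sqrt t)^2\NN T-\bigl(k-\tfrac12\bigr)\log(4\eps),\qquad u_k^\eps:=\exp h_k^\eps .
\end{equation}
We extend $h_k^\eps(T,\cdot)$ to $\R$ by linear interpolation.

Let $p_T(y)$ be the density of the centered Gaussian law of variance $T$. The partition function of \cite{OW} is the chaos series $\mathcal Z_k(T,y):=p_T(y)^k\bigl(1+\sum_{m\ge1}\int\mathcal R_m\,d\xi^{\otimes m}\bigr)$. Here $\xi$ is a space-time white noise, the integrals are over ordered times, and $\mathcal R_m$ is the $m$-point correlation function of $k$ non-intersecting Brownian bridges from $(0,0)$ to $(T,y)$. With $\mathcal Z_0:=1$, the \emph{KPZ line ensemble} is
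\begin{equation}
\label{eq:KPZLE}
\mathcal H_k(T,y):=\log\Bigl(d_k(T)\frac{\mathcal Z_k(T,y)}{\mathcal Z_{k-1}(T,y)}\Bigr),\qquad d_k(T):=(k-1)!\,T^{1-k}.
\end{equation}

\begin{theorem}
\label{thm:fixed}
For every $T>0$, as $\eps\to0$, the ensemble $(h_k^\eps(T,\cdot))_{k\ge1}$ converges in law to $(\mathcal H_k(T,\cdot))_{k\ge1}$, uniformly on compact subsets of $\Z_{\ge1}\times\R$.
\end{theorem}

The proof uses three known results.
\begin{enumerate}[(K1)]
\item The field $u_1^\eps$ converges in law to $\mathcal Z_1$, locally uniformly on $(0,\infty)\times\R$ \cite{ACQ}.
\item The ensemble $h_j=\mathcal H_j(T,\cdot)$ has the following Gibbs property (\cite{CH} and \cite[Corollary 1.9]{N}). Given everything except the first $k$ curves on an interval $(a,b)$, these curves are independent Brownian bridges reweighted by $\exp\bigl(-\sum_{j=1}^k\int_a^be^{h_{j+1}-h_j}\bigr)$.
\item The law of a sequence of random continuous curves with this Gibbs property is determined by the law of its first curve \cite[Theorem 1.1]{D2}.
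\end{enumerate}

Dimitrov \cite{D2} proposed to use (K3) for Hall-Littlewood processes; see also the conjectures in \cite[Section 7.3]{D1}. The missing step is tightness. The discrete Gibbs property, found by Corwin and Dimitrov \cite{CD}, is not monotone in the boundary data. For fixed $t$ a weak form of monotonicity is enough, and Aggarwal, Corwin and Hegde \cite{ACH} proved convergence to the Airy line ensemble in that regime. However, the constant in weak monotonicity degenerates as $t\to1$. We use instead an inequality which holds uniformly in $t$: the sum $H_1+\dots+H_k$ is concave up to an error of random walk size (Proposition \ref{prop:concave}).

\subsection{A stochastic PDE for the KPZ line ensemble}

Let $\xi_1,\xi_2,\dots$ be independent space-time white noises with respect to a common filtration. Consider the system
\begin{equation}
\label{eq:spde}
\partial_Tu_1=\tfrac12\partial_y^2u_1+u_1\xi_1,\qquad
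\partial_Tu_k=\tfrac12\partial_y^2u_k+u_k\xi_k-\frac{u_k^2}{u_{k-1}},\quad k\ge2 .
\end{equation}
Formally, $h_k=\log u_k$ solves the KPZ equation with the additional drift $-e^{h_k-h_{k-1}}$.

\begin{definition}
\label{def:sol}
A \emph{narrow wedge solution} is a sequence of positive, continuous, adapted fields $u_k$ on $(0,\infty)\times\R$ which satisfy \eqref{eq:spde} in the It\^o sense when tested against functions in $C_c^\infty(\R)$, and which start as follows. The field $u_1$ is the usual solution with initial condition $\delta_0$. For $k\ge2$ and $y\in\R$,
\begin{equation}
\label{eq:IC}
\sqrt T\,u_k(T,\sqrt T\,y)\to\infty\quad\text{in probability as }T\to0 .
\end{equation}
\end{definition}

Condition \eqref{eq:IC} says that the lower layers start from an infinite multiple of $\delta_0$. No growth condition in $y$ is imposed.

\begin{theorem}
\label{thm:spde}
A narrow wedge solution exists and is unique, and $u_k$ is a measurable function of $\xi_1,\dots,\xi_k$. For every $T>0$, the sequence $(\log u_k(T,\cdot))_{k\ge1}$ has the law of the KPZ line ensemble $(\mathcal H_k(T,\cdot))_{k\ge1}$.
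\end{theorem}

\begin{theorem}
\label{thm:main}
As $\eps\to0$, the sequence $(h_k^\eps)_{k\ge1}$ converges in law to $(\log u_k)_{k\ge1}$, uniformly on compact subsets of $\Z_{\ge1}\times(0,\infty)\times\R$.
\end{theorem}

The space-time field $\mathcal H_1$ determines $\xi$, and hence all the $\mathcal H_k$. In contrast, $(u_1,u_2)$ determines the noise $\xi_2$, which is independent of $u_1$. So the conjecture of \cite{BM} is true at each fixed time, and its space-time version is false. The system \eqref{eq:spde} can be viewed as an analog of the finite-dimensional diffusions of Warren \cite{War} and O'Connell \cite{OC}, in which every particle has its own noise and the fixed time laws agree with those produced by RSK.

\begin{remark}
Theorem \ref{thm:spde} can be checked by hand at low orders. Without noise the solution is $d_k(T)p_T(y)$, in agreement with \eqref{eq:KPZLE}. Let $b_r$ be the density at time $r$ of the standard Brownian bridge. To first order in the noise, the fluctuation of $\log(u_1u_2)(1,0)$ is $\iint b_r(z)((2-r)\xi_1+r\xi_2)$, while that of $\log\mathcal Z_2(1,0)$ is $\iint b_r(z)(1+\frac{z^2}{r(1-r)})\xi$. Both variances equal $\frac{11}4\iint b_r(z)^2$.
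\end{remark}

The difficulty in Theorem \ref{thm:main} is that the microscopic Hopf-Cole transform linearizes the first layer only. The drift of $u_k^\eps$, $k\ge2$, contains a term of size $\eps^{-1}$, and the process is not stationary. We replace this term by its conditional expectation at a single site, using a non-stationary form of the Kipnis-Varadhan inequality \cite{KV}. The conditional expectation can be computed, and it produces the term $-u_k^2/u_{k-1}$.

\subsection*{Further directions}

We treat the step initial condition only, and we do not consider the multi-layer vertex models of \cite{BM}. The limit $T\to\infty$ in \eqref{eq:spde} suggests a construction of the Airy line ensemble from independent directed landscapes. We do not prove such a statement here.

\section{Multi-layer ASEP and Hall-Littlewood processes}
\label{sec:HL}

\subsection{The RSK algorithm column by column}
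\label{sec:rsk}

We write $\la'_k$ for the length of the $k$-th column of a Young diagram $\la$. The Hall-Littlewood RSK algorithm \cite[Sections 3.3 and 3.6]{BM} takes interlacing diagrams $\la\prec\mu$, $\la\prec\nu$ and an integer $r\ge0$, and returns a random diagram $\rho$.

\begin{lemma}
\label{lem:rsk}
Put $\si_k=1+2\la'_k-\mu'_k-\nu'_k$ and $X_k=t^{\mu'_k-\mu'_{k+1}}$, and apply \textup{(R1)--(R3)} with $c_0=r$. Then $\rho$ can be sampled by setting $\rho'_k=\la'_k+1-\si_k$ if layer $k$ flips, and $\rho'_k=\la'_k+1$ if it stays.
\end{lemma}

\begin{proof}
The algorithm fills the vertices of a rectangular grid with signatures $\Lambda$. The south-west, south-east, north-west and north-east corners carry $\la,\nu,\mu,\rho$. Along each edge one cell is added. We label the edge by the column of this cell, which is the label of \cite{BM} plus one. Labels increase strictly along every grid line. A square with different south and west labels copies them to its north and east sides. A square with both inputs equal to $k$ has both outputs equal to $k$ (a zero-box) or to $k+1$ (a one-box). The latter squares can be revealed in the order of increasing $k$.

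Let $c_k$ be the number of one-boxes with input $k$. Summing the mixed differences of $\Lambda'_k$ over all squares gives
\begin{equation}
\label{eq:carry}
\rho'_k-\la'_k-1+\si_k=c_{k-1}-c_k .
\end{equation}
Suppose that $c_{k-1}\ge1$, and pick a one-box with input $k-1$. Go from $\la$ north to its row, east to its south-west corner, across it, east to the boundary, and north to $\rho$. The labels met before the square are less than $k-1$, and those met after it exceed $k$. Hence $\rho'_k=\la'_k+1$, and \eqref{eq:carry} gives (R1).

Suppose that $c_{k-1}=0$. Then the label $k$ can only enter through the south and west sides. If $\si_k\ge0$, it enters through at most one of them, so $c_k=0$ and \eqref{eq:carry} gives (R1) or (R2). If $\si_k=-1$, exactly one square has both inputs equal to $k$, and layer $k$ flips if and only if it is a zero-box. A path as above shows that at its south-west corner $\Lambda'_{k-1}=\rho'_{k-1}$ and $\Lambda'_k=\la'_k$. Therefore the horizontal edge ending at this corner has label $k-1$ exactly when $\rho'_{k-1}>\mu'_{k-1}$, and the vertical one exactly when $\rho'_{k-1}>\nu'_{k-1}$. There are three cases in \cite[Definition 3.4]{BM}.
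\begin{itemize}
\item Exactly one edge has label $k-1$. Then $\si_{k-1}=0$, and a zero-box has probability $t$.
\item Neither has. Then layer $k-1$ is a peak that flipped. A zero-box has probability $(t-t^m)/(1-t^m)$, where $m=\la'_{k-1}-\la'_k$, so that $t^m=tX_{k-1}$.
\item Both have. Then the square repeats the type of its south-west neighbor. That neighbor is a zero-box if layer $k-1$ is a valley that flipped, and a one-box if it is a peak that stayed.
\end{itemize}
This is (R3). Finally, the input $r$ is encoded in \cite{BM} by adjoining a part $-V-r$ to $\la$ and a part $-V$ to $\nu$, with $V\ge1$. In the columns $k\le0$ this creates $r$ valleys followed by $V$ slopes. The first valley follows a peak with $X=1$, so it stays. Hence $c_0=r$ and $\si_0=0$.
\end{proof}

Let $\Lambda(i,n)$ be the Hall-Littlewood RSK field \cite[Section 3.8]{BM} with all parameters equal to $\alpha$, where $\alpha^2=1-(1-t)\varkappa$. Encode its $n$-th row by the paths
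\begin{equation}
\label{eq:encode}
H_k(x)=2\bigl(\Lambda(n+x,n)'_k-n\bigr)-x,\qquad x\ge-n,
\end{equation}
extended by $-|x|$ for $x<-n$. By Lemma \ref{lem:rsk}, the next row is obtained by applying (R1)--(R3) at all sites from left to right, with independent inputs $r$. As $\varkappa\to0$ we have $\PP(r=0)\sim\varkappa$, and $\PP(r=j)\sim(1-t)\varkappa$ for $j\ge1$. The first $k$ layers range over a countable set and have finitely many peaks and valleys, whose number grows by at most $2k$ per jump. So the chain of Section \ref{sec:model} does not explode, and the row $n=\lfloor\tau/\varkappa\rfloor$ converges in law to it. This limit is the multi-layer ASEP of \cite[Section 4.8]{BM}.

\subsection{Gibbs property}

For two paths $H\ge H'$ on an integer interval $I$ put
$$
W_I(H,H'):=\prod_x\bigl(1-t^{(H(x)-H'(x))/2}\bigr),
$$
where the product is over the steps $x\to x+1$ in $I$ on which $H$ goes down and $H'$ goes up. Put $W_I:=0$ if the paths are not ordered.

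A row of the RSK field is an ascending Hall-Littlewood process \cite[Proposition 3.10]{BM}. Under \eqref{eq:encode}, the product of its branching coefficients $\psi$ \cite[Chapter III.5]{M} over $I$ becomes $\prod_jW_I(H_j,H_{j+1})$. This gives the following property \cite{CD}. It consists of linear relations between probabilities, so it survives the limit $\varkappa\to0$.

\begin{enumerate}[(G)]
\item Given everything except the values of $H_1,\dots,H_k$ in the interior of $I$, these paths are independent uniform bridges reweighted by $\prod_{j=1}^kW_I(H_j,H_{j+1})$.
\end{enumerate}

Let $\Pf$ denote the law obtained by omitting the factor with $j=k$. After the addition of a constant, the numbers $(H_j(x)+x)/2$, $j\le k$, are the column lengths of interlacing diagrams. Hence the generating function under $\Pf$ of the increments of their sum is proportional to a skew Hall-Littlewood polynomial, which is symmetric. Therefore
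\begin{equation}
\label{eq:exch}
\text{under $\Pf$ the increments of }S_k:=H_1+\dots+H_k\text{ are exchangeable.}
\end{equation}

Fix $x$ and $k$. A \emph{fiber} is the set of configurations of the first $k$ layers with prescribed values away from $x$. The numbers $X_j=X_j(x)$ and the set of slopes at $x$ are constant on a fiber. Its elements are described by the signs $\si_j=\pm1$ of the remaining layers. Put
$$
w(\si):=\prod_{j<k}w_j(\si_j,\si_{j+1}),\qquad w_j(-1,1):=1-X_j,\quad w_j(1,-1):=1-tX_j,\quad w_j:=1\text{ otherwise}.
$$
On a fiber, $W_I(H_j,H_{j+1})$ is proportional to $w_j$ for $I=[x-1,x+1]$. In particular, it is constant if one of the two layers is a slope.

The weight $w_k$ does not always favor a peak in layer $k$. It does so after averaging over all lower layers.

\begin{lemma}
\label{lem:fiber}
At any time, the restriction of the law of the first $k$ layers to a fiber has the form $w(\si)g(\si_k)$ with $g(1)\ge g(-1)\ge0$.
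\end{lemma}

\begin{proof}
The claim is stable under limits and mixtures. So it is enough to prove it for a row of the RSK field, conditionally on all layers away from $x$. Only finitely many layers are not slopes at $x$. Let $g_j(\si_j)$ be the sum of $\prod_{i\ge j}w_i$ over $\si_{j+1},\si_{j+2},\dots$; we need to consider $g_k$. If layer $j+1$ is a slope, then $g_j(1)=g_j(-1)$. Otherwise
$$
g_j(1)-g_j(-1)=X_j\bigl(g_{j+1}(1)-t\,g_{j+1}(-1)\bigr).
$$
The claim follows by downward induction on $j$.
\end{proof}

\subsection{Concavity of partial sums}

\begin{proposition}
\label{prop:concave}
For all $t\in(0,1)$, all times, all $x\in\Z$, $k,n\ge1$ and $\theta\ge0$,
$$
\E\exp\Bigl(\theta\bigl[S_k(x+n)+S_k(x-n)-2S_k(x)\bigr]\Bigr)\le\exp(2k^2\theta^2n).
$$
\end{proposition}

\begin{proof}
Write $\nabla_i=S_k(i+1)-S_k(i)$ and $\Phi(\beta)=\E\exp\sum_{i=x-n}^{x+n-1}\beta_i\nabla_i$. We claim that $\Phi$ does not decrease when two adjacent entries $\beta_{i-1}<\beta_i$ are exchanged.

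On a fiber at $i$ the sum $\nabla_{i-1}+\nabla_i$ is constant, and $\nabla_{i-1}-\nabla_i=2|\si|$, where $|\si|:=\si_1+\dots+\si_k$. By Lemma \ref{lem:fiber} we need to show that
$$
\sum_\si w(\si)g(\si_k)z^{|\si|}\ge\sum_\si w(\si)g(\si_k)z^{-|\si|},\qquad z\ge1 .
$$
By \eqref{eq:exch} the two sides agree for $g\equiv1$. Next, $w_j(1,1)w_j(-1,-1)\ge w_j(1,-1)w_j(-1,1)$, so the probability measure proportional to $w(\si)z^{|\si|}$ satisfies the FKG inequality. Under this measure the derivative in $\log z$ of the mean of $g(\si_k)$ is the covariance of $g(\si_k)$ and $|\si|$, which is nonnegative. This proves the claim.

The expectation in the proposition equals $\Phi(-\theta,\dots,-\theta,\theta,\dots,\theta)$. Every rearrangement of this vector is reached by exchanges of the above kind, so $\Phi$ is at least as large there. Average over the $2^n$ rearrangements with $\beta_{x+i}=-\beta_{x-n+i}=\pm\theta$. We get the upper bound $\E\prod_{i=0}^{n-1}\cosh\bigl(\theta(\nabla_{x+i}-\nabla_{x-n+i})\bigr)$. It remains to use $|\nabla_i|\le k$ and $\cosh a\le e^{a^2/2}$.
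\end{proof}

\subsection{An observable}

From now on we use the scaling \eqref{eq:scaling} and write $s_k^\eps:=h_1^\eps+\dots+h_k^\eps$. Constants $c,C>0$ may change from line to line and do not depend on $\eps$.

\begin{lemma}
\label{lem:moment}
For every $k\ge1$, $T>0$ and $\kappa\in\R$ there is $C$ such that $\E\exp s_k^\eps(T,y)\le Ce^{-\kappa y}$ for all small $\eps$ and all $y\in\eps\Z$.
\end{lemma}

\begin{proof}
For $\la=\Lambda(n+x,n)$, \cite[Proposition 2.7(b)]{BM} states that
$$
\E\,t^{-\la'_1-\dots-\la'_k}=\frac{(-1)^{k(k-1)/2}}{k!}\oint\!\cdots\!\oint\prod_{i<j}(z_i-z_j)^2\prod_{i=1}^k\Bigl(\frac{1+\alpha z_i}{1+t\alpha z_i}\Bigr)^{n}\Bigl(\frac{z_i+\alpha/t}{z_i+\alpha}\Bigr)^{n+x}\frac{dz_i}{2\pi\ii z_i^k},
$$
with contours $|z_i|=t^{-1/2}$. Multiply by $t^{k(n+x/2)}$ and let $\varkappa\to0$. With $\zeta_i=\frac{1+tz_i}{\sqrt t(1+z_i)}$ we obtain
$$
\E\,e^{s_k^\eps(T,\eps x)}=\frac{(-1)^{k(k-1)/2}}{k!\,(4\eps)^{k^2/2}}\oint\!\cdots\!\oint\prod_{i<j}(z_i-z_j)^2\prod_{i=1}^k\zeta_i^{x}\exp\Bigl(\frac{T(\zeta_i+\zeta_i^{-1}-2)}{2\eps^2}\Bigr)\frac{dz_i}{2\pi\ii z_i^k}.
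$$
In the variables $\zeta_i$ the contours are unit circles, and the singularities are at $0,\sqrt t,1/\sqrt t,\infty$. So we may move the contours to $\zeta_i=e^{\eps(\ii v_i-\kappa)}$, $|v_i|\le\pi/\eps$. These circles are at distance at least $c\sqrt\eps$ from $t^{\pm1/2}$. From $z=(1-\sqrt t\zeta)/(\sqrt t\zeta-t)$ we get
$$
|z_i|\ge c,\qquad|z_i-z_j|\le C\sqrt\eps\,|v_i-v_j|,\qquad|dz_i|\le C\sqrt\eps\,dv_i .
$$
Also $|\zeta_i^x|=e^{-\kappa\eps x}$, and the exponential factor has modulus at most $Ce^{-cv_i^2}$. The powers of $\eps$ cancel, which gives the bound $Ce^{-k\kappa y}$. Since $\kappa$ is arbitrary, the lemma follows.
\end{proof}

\section{The fixed time limit}
\label{sec:fixed}

In this section $T>0$ is fixed, and we often omit $T$ and $\eps$ from the notation. Endpoints of intervals are rounded to $\eps\Z$.

\subsection{Almost concave functions}

Call a function $f$ on $[-R,R]\cap\eps\Z$ \emph{$A$-concave} if for all $a<y<b$ in its domain
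$$
f(y)\ge\frac{b-y}{b-a}f(a)+\frac{y-a}{b-a}f(b)-A\min(y-a,b-y)^{1/3}.
$$

\begin{lemma}
\label{lem:A}
Fix $k$ and $R$. Let $A^\eps(T)$ be the least $A\ge0$ for which $s_1^\eps(T,\cdot),\dots,s_k^\eps(T,\cdot)$ are $A$-concave on $[-R,R]$. Then $\PP(A^\eps(T)>A)\le Ce^{-cA^2}$, with constants that do not depend on $T$.
\end{lemma}

\begin{proof}
Let $f=s_j$, $j\le k$. Let $A_0\ge0$ be the least number such that $f(y-\ell)+f(y+\ell)-2f(y)\le A_0\ell^{1/3}$ whenever $\ell=2^m\eps$, $y\in\ell\Z$ and $y\pm\ell\in[-R,R]$. By Proposition \ref{prop:concave}, one such second difference exceeds $A\ell^{1/3}$ with probability at most $\exp(-A^2\ell^{-1/3}/8k^2)$. A union bound gives $\PP(A_0>A)\le Ce^{-cA^2}$. It remains to show that $f$ is $CA_0$-concave.

By successive bisection, on every interval between neighboring points of $\ell\Z$ the function $f$ is at least its chord minus $CA_0\ell^{1/3}$. Fix $a<b$ and put $d(y)=\min(y-a,b-y)$. Let $F$ be $f+Kd^{1/3}$ minus the chord of $f$ over $[a,b]$. Suppose that $F$ has a negative minimum on $[a,b]$, attained at $y_*$.

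Let $\ell$ be the largest number $2^m\eps$ not exceeding $\max(\eps,d(y_*)/2)$. Since $d^{1/3}$ is concave, there is $y\in\ell\Z$ with $|y-y_*|<\ell$ and $F(y)\le F(y_*)+CA_0\ell^{1/3}$. The interval $[y-\ell,y+\ell]$ lies in $[a,b]$, and $d\le6\ell$ on it. So the second difference of $d^{1/3}$ over it is at most $-c\ell^{1/3}$. Therefore
$$
0\le F(y-\ell)+F(y+\ell)-2F(y_*)\le(CA_0-cK)\ell^{1/3}.
$$
This is impossible for $K>CA_0/c$.
\end{proof}

\begin{lemma}
\label{lem:three}
Let $f$ be $A$-concave on $[-R,R]$. Suppose that $|f|\le M$ at three points $y_1<y_2<y_3$ at mutual distances at least $1$. Then, with $C=C(R)$, we have $f\le C(A+M)$ on $[-R,R]$, and the $C^{1/3}$ norm of $f$ on $[y_1+\frac12,y_3-\frac12]$ is at most $C(A+M)$.
\end{lemma}

\begin{proof}
For the upper bound at $y$, apply the definition to the triple $(y,y_2,y_3)$ if $y<y_2$, and to $(y_1,y_2,y)$ if $y>y_2$. The triple $(y_1,y,y_3)$ gives a lower bound on $[y_1,y_3]$. For $y<y'$ in the smaller interval, the triples $(y,y',y_3)$ and $(y_1,y,y')$ then bound $f(y)-f(y')$ and $f(y')-f(y)$ by $C(A+M)|y-y'|^{1/3}$.
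\end{proof}

\subsection{Tightness}

By \eqref{eq:scaling},
\begin{equation}
\label{eq:gap}
t^{(H_j(x)-H_{j+1}(x))/2}=4\eps\,e^{h_{j+1}(\eps x)-h_j(\eps x)} .
\end{equation}
Let $I$ be the integer interval corresponding to $[a,b]$. For fixed $M\in\R$ and small $\eps$ we get
\begin{equation}
\label{eq:Wlow}
W_I(H_j,H_{j+1})\ge\exp\bigl(-8(b-a)e^M\bigr)\qquad\text{if }h_{j+1}-h_j\le M\text{ on }[a,b].
\end{equation}
Rescaled uniform bridges with bounded endpoints stay bounded with probability close to $1$. Consequently, if the rescaled boundary data are bounded, the laws (G) and $\Pf$ have densities bounded uniformly in $\eps$ with respect to independent uniform bridges.

\begin{proposition}
\label{prop:tight}
For every $k$, the functions $h_k^\eps(T,\cdot)$ are tight in $C(\R)$ as $\eps\to0$.
\end{proposition}

\begin{proof}
For $k=1$ this follows from (K1), since $\mathcal Z_1>0$. Let $k\ge2$, and assume that $h_1,\dots,h_{k-1}$ are tight. We first show that for all $a,\eta>0$ there are $b>a$ and $M$ such that
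\begin{equation}
\label{eq:notlow}
\PP\bigl(\max\nolimits_{[a,b]}h_k\le-M\bigr)\le5\eta\qquad\text{for small }\eps .
\end{equation}
As in \cite{CH}, the reason is that the upper curves can only bend if layer $k$ supports them.

Write $s=s_{k-1}$. Choose $K$ such that $4k^2/K^2\le\eta$ and $\PP(|s(a)|+|s(a+1)|>K)\le\eta$. By Lemma \ref{lem:moment} with $\kappa=2K+1$, we can choose $b>a+1$ such that $s(b)\le-K-2K(b-a)$ with probability at least $1-\eta$. Choose $K'$ such that $h_1,\dots,h_{k-1}$ are bounded by $K'$ in absolute value at $a$ and $b$ with probability at least $1-\eta$. Let $E$ be the event that these last bounds hold, that $s(b)-s(a)\le-2K(b-a)$, and that $h_k\le-M$ on $[a,b]$. The probability in \eqref{eq:notlow} is at most $\PP(E)+3\eta$.

Apply (G) to the first $k-1$ layers on $[a,b]$. The event $E$ is determined by the conditioning, and we work on it. Under $\Pf$ we have $\min h_{k-1}\ge-K''$ with probability at least $1/2$, where $K''$ does not depend on $M$. By \eqref{eq:Wlow}, for large $M$ the factor $W_I(H_{k-1},H_k)$ has $\Pf$-mean at least $1/4$. So the conditional law is at most $4\Pf$. By \eqref{eq:exch}, under $\Pf$ the increment $s(a+1)-s(a)$ has mean at most $-2K$ and variance at most $k^2$. Chebyshev's inequality gives
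$$
\PP(E)\le\PP\bigl(s(a+1)-s(a)<-K\bigr)+4k^2/K^2\le2\eta .
$$
This proves \eqref{eq:notlow}. The same argument applies to $[-b,-a]$.

Thus, with probability close to $1$, the function $s_k$ is bounded below at some point of $[-b,-a]$ and at some point of $[a,b]$. By Lemma \ref{lem:A} it is then bounded below on $[-a,a]$. By Lemma \ref{lem:moment} it is bounded above at $-a$, $0$ and $a$. Lemma \ref{lem:three} shows that its $C^{1/3}$ norm on $[-a+1,a-1]$ is tight. Since $a$ is arbitrary, $s_k$ and $h_k=s_k-s_{k-1}$ are tight.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
By Proposition \ref{prop:tight} and (K1)--(K3), it is enough to show that every limit point has the Gibbs property in (K2). Using the Skorokhod representation, it suffices to show that the laws (G) converge to the law in (K2) along any sequence of boundary data whose rescalings converge uniformly.

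The uniform bridges converge to Brownian bridges, and the weights lie in $[0,1]$. Write $\nabla H(x)=H(x+1)-H(x)$. By \eqref{eq:gap}, as long as the rescaled paths are bounded,
$$
\log W_I(H_j,H_{j+1})=-\eps\sum_xe^{h_{j+1}(\eps x)-h_j(\eps x)}\bigl(1-\nabla H_j(x)\bigr)\bigl(1+\nabla H_{j+1}(x)\bigr)+O(\eps).
$$
Over any subinterval, the sums $\eps\sum\nabla H_j$ and $\eps\sum\nabla H_{j+1}$ are $O(\sqrt\eps)$. The sum $\eps\sum\nabla H_j\nabla H_{j+1}$ tends to $0$ in $L^2$. Indeed, the bridge $H_j$ is independent of $H_{j+1}$, and $\E\nabla H_j(x)\nabla H_j(x')=O(\eps)$ for $x\ne x'$. By equicontinuity, $\log W_I+\int_a^be^{h_{j+1}-h_j}\to0$ in probability, as required.
\end{proof}

We will also need the following averaging property.

\begin{lemma}
\label{lem:mix}
Let $F$ be a function of $(\si_1,\dots,\si_k)$. Let $\bar F$ be its mean when the $\si_j$ are independent and take the values $1,0,-1$ with probabilities $\frac14,\frac12,\frac14$. Let $g^\eps$ be random functions which are tight in $C(\R)$ and supported in a fixed interval. Then, at time $T$,
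$$
\eps\sum_xg^\eps(\eps x)\bigl(F(\si(x))-\bar F\bigr)\to0\quad\text{in probability}.
$$
\end{lemma}

\begin{proof}
By equicontinuity it is enough to consider the indicator of an interval in place of $g^\eps$. For independent uniform bridges with bounded rescaled endpoints, any fixed number of steps are asymptotically independent and symmetric. So the second moment of the sum tends to $0$. By Proposition \ref{prop:tight}, outside an event of small probability the law (G) has a bounded density with respect to such bridges.
\end{proof}

\section{The limiting equations}
\label{sec:spde}

\subsection{Preliminaries}

Let $G(s,z;T,y)$ be the Green's function of $\partial_Tu=\frac12\partial_y^2u+u\xi$, and let $\bar G=G/p_{T-s}(y-z)$. We use the following facts from \cite{AJRS}, for times in a bounded interval. Almost surely $\bar G$ is positive and continuous on $\{s\le T\}$, it is at most a random constant times $1+y^4+z^4$, and $G$ satisfies the Chapman-Kolmogorov identity. All positive and negative moments of $\bar G$ are bounded (see also \cite{MF}). Together with the chaos expansion, this gives
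\begin{equation}
\label{eq:Gmom}
\|\bar G^{\pm1}-1\|_{L^q}\le C_q(T-s)^{1/4},\qquad q\ge1 .
\end{equation}
Put $Z(r,z)=G(0,0;r,z)$. Almost surely, for all $(T,y)$ there is a polymer measure $\QQ=\QQ_{T,y}$ on continuous paths $B$ from $(0,0)$ to $(T,y)$. Run backward in time, $B$ is a Markov process, and the density of $B_s$ given $B_r=z'$ is $Z(s,z)G(s,z;r,z')/Z(r,z')$. We also write $\QQ$ for the expectation under this measure.

\subsection{Duhamel formula and positivity}

The next lemma concerns one equation of \eqref{eq:spde}, with $U$ in the role of $u_{k-1}$. We include stopping times for use in Section \ref{sec:dyn}.

\begin{lemma}
\label{lem:duhamel}
Let $0<T_0<T_1$. Let $U>0$ be a continuous adapted field on $[T_0,T_1]\times\R$ which is almost surely bounded and satisfies $\E\iint Ue^{|y|}<\infty$. Let $\theta_M\uparrow\theta$ be stopping times with values in $[T_0,T_1]$. Suppose that $u\ge0$ is an adapted, locally square integrable weak solution of
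$$
\partial_Tu=\tfrac12\partial_y^2u+u\xi-f,\qquad f:=u^2/U,
$$
on $[T_0,\theta_M]\times\R$ for every $M$. Then the following statements hold.

\textup{a)} The field $u$ has a continuous version on $(T_0,\theta]\times\R$, and for $T_0<s<T\le\theta$
\begin{equation}
\label{eq:duhamel}
u(T,y)=\int G(s,z;T,y)u(s,z)\,dz-\int_s^T\!\!\int G(r,z;T,y)f(r,z)\,dz\,dr .
\end{equation}

\textup{b)} For $s>T_0$, the field $u$ is almost surely bounded on $[s,\theta]\times\R$, and the integral of $ue^{|y|}$ over this set has finite mean.

\textup{c)} If $u(s,\cdot)>0$ for some $s\in(T_0,\theta)$, then $u>0$ on $[s,\theta]\times\R$.
\end{lemma}

\begin{proof}
We start with an a priori bound of Keller-Osserman type. Take $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$ and $\chi(0)=1$, and let $\psi=(T-T_0)^2\chi(y/n)^4\cosh y$. Then $(\partial_T\psi+\frac12\psi'')^2\le C\psi\cosh y$, uniformly in $n\ge1$. Hence
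$$
u\,(\partial_T\psi+\tfrac12\psi'')\le\tfrac12f\psi+CU\cosh y .
$$
Test the equation against $\psi$, localize the martingale, take expectations, and let $n,M\to\infty$. Fatou's lemma gives
\begin{equation}
\label{eq:KO}
\sup_T\E\Bigl[\mathbf 1_{T<\theta}(T-T_0)^2\int u(T,y)e^{|y|}dy\Bigr]+\E\int_{T_0}^\theta\!\!\int(r-T_0)^2fe^{|y|}\,dy\,dr<\infty .
\end{equation}

Fix a rational $s>T_0$ and work on $\{s<\theta\}$. By \eqref{eq:KO}, both $f$ and $u^2=fU$ are integrable on $[s,\theta]\times\R$. Let $\tilde u$ be the right-hand side of \eqref{eq:duhamel}. By the stochastic Fubini theorem it solves the linear equation with forcing $-f$. It is also square integrable. To see this, stop when the total mass of $u(s,\cdot)$ and $f$ reaches a given level, apply the Cauchy-Schwarz inequality, and use that $G(r,\cdot\,;\cdot,\cdot)$ is independent of the past at time $r$, with $\E\iint G^2\,dy\,dT\le C$.

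So $u-\tilde u$ is a square integrable solution of the linear stochastic heat equation with zero initial data. Stopping it when its space-time $L^2$ norm reaches a given level, and applying Gronwall's lemma to its mild form, we get $u=\tilde u$.

In particular, $u$ is at most the first term of \eqref{eq:duhamel}, which is bounded on $[s',T_1]\times\R$ for $s'>s$. With \eqref{eq:KO} this gives b). It also shows that $f$ is locally bounded after time $s$. Together with \eqref{eq:KO} and the bound on $\bar G$, this implies that $\tilde u$ is continuous on $(s,\theta]\times\R$. The Chapman-Kolmogorov identity extends \eqref{eq:duhamel} to all $s$, which proves a).

Put $v=u/Z$ and $\gamma=Z/U$, and write $v_r=v(r,B_r)$, $\gamma_r=\gamma(r,B_r)$. After division by $Z$, formula \eqref{eq:duhamel} says that
\begin{equation}
\label{eq:mart}
v_r-\int_r^T\gamma_{r'}v_{r'}^2\,dr'\quad\text{is a continuous $\QQ_{T,y}$-martingale as $r$ decreases.}
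\end{equation}
Thus $v_r\exp(-\int_r^T\gamma v)$ is a nonnegative local martingale. So $v(T,y)\ge\QQ[v_s\exp(-\int_s^T\gamma v)]$, which proves c).
\end{proof}

By b) and induction, Lemma \ref{lem:duhamel} applies to every equation of \eqref{eq:spde} with $k\ge2$, for any narrow wedge solution and on any interval $[T_0,T_1]$.

\subsection{Uniqueness}

In this section $O(T^a)$ denotes a random field whose $L^q$ norm is at most $C_qT^a$ for every $q$, uniformly in $y\in\R$ and in bounded $T$. Relation \eqref{eq:mart} is a backward stochastic differential equation with an infinite terminal value. The bounds \eqref{eq:upper} and \eqref{eq:lower} below are modeled on those known for such equations \cite{AJK}.

\begin{proposition}
\label{prop:unique}
Let $(u_1,\dots,u_k)$ satisfy Definition \ref{def:sol} for the first $k$ equations. Then
\begin{equation}
\label{eq:short}
\bigl(u_k(T,y)/d_k(T)p_T(y)\bigr)^{\pm1}=1+O(T^{1/4}).
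\end{equation}
Moreover, $u_k$ is a measurable function of $\xi_1,\dots,\xi_k$, and this function is the same for all solutions.
\end{proposition}

\begin{proof}
For $k=1$ this follows from the definition and \eqref{eq:Gmom}. Let $k\ge2$ and assume the statement for $k-1$. We use the notation above with $\xi=\xi_k$, $U=u_{k-1}$ and $u=u_k$. Then $(d_{k-1}(r)\gamma(r,z))^{\pm1}=1+O(r^{1/4})$. The density of $B_r$ under $\QQ$ with respect to the marginal of the Brownian bridge has bounded moments. So such estimates remain true at $z=B_r$, with moments taken under $\E\QQ$.

By \eqref{eq:mart}, $\frac{d}{dr}\QQ[v_r]=-\QQ[\gamma_rv_r^2]$. For a deterministic function $m$ with $m(s)=0$ and $m(T)=1$ we therefore have
\begin{equation}
\label{eq:upper}
v(T,y)=\int_s^T\QQ\bigl[2mm'v_r-m^2\gamma_rv_r^2\bigr]dr\le\int_s^Tm'(r)^2\,\QQ[1/\gamma_r]\,dr .
\end{equation}
Take $m(r)=(\frac{r-s}{T-s})^{k-1}$ and let $s\to0$. This gives $v(T,y)\le d_k(T)(1+O(T^{1/4}))$.

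For $\eta>0$, It\^o's formula for the bounded convex function $1/(v+\eta)$ gives
$$
\frac1{v(T,y)+\eta}\le\QQ\Bigl[\frac1{v_s+\eta}\Bigr]+\int_s^T\QQ[\gamma_r]\,dr .
$$
By \eqref{eq:IC} and dominated convergence, the first term on the right tends to $0$ in $L^1$ as $s\to0$. Letting $\eta\to0$ we get
\begin{equation}
\label{eq:lower}
\frac1{v(T,y)}\le\int_0^T\QQ[\gamma_r]\,dr=\frac{1+O(T^{1/4})}{d_k(T)} .
\end{equation}
The two bounds prove \eqref{eq:short}. It follows that
\begin{equation}
\label{eq:kill}
\gamma_rv_r=\frac{k-1}r+O(r^{-3/4}).
\end{equation}

Now take two solutions, and couple them so that they have the same noises and are conditionally independent given these. By induction they have the same $U$. The corresponding fields $v$ and $\tilde v$ both satisfy \eqref{eq:mart}, which is a statement about a fixed realization. Hence $(v_r-\tilde v_r)\exp(-\int_r^T\gamma(v+\tilde v))$ is a local martingale. It is dominated by the submartingale $v_r+\tilde v_r$, so it is a martingale, and
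$$
\E|v-\tilde v|(T,y)\le\E\QQ\Bigl[(v_s+\tilde v_s)\exp\Bigl(-\int_s^T\gamma_r(v_r+\tilde v_r)\,dr\Bigr)\Bigr].
$$
By \eqref{eq:kill}, the part of the integral over $[s,s^{1/4}]$ equals $\frac32(k-1)\log(1/s)+O(s^{1/16})$. So the exponential is at most $e\,s^{3(k-1)/2}$ outside an event whose probability is smaller than any power of $s$. Since $v_s+\tilde v_s=O(s^{1-k})$, the right-hand side tends to $0$ as $s\to0$. Thus $v=\tilde v$. Two conditionally independent random variables which coincide almost surely are the same function of the conditioning, and the proof is complete.
\end{proof}

\section{The space-time limit}
\label{sec:dyn}

Throughout this section $\delta:=1-t\sim2\sqrt\eps$, and $\eps$ is so small that $t\ge1/2$. For functions on $\eps\Z$ we write $\langle f,\varphi\rangle=\eps\sum_xf(\eps x)\varphi(\eps x)$ and $\Delta_\eps f(y)=\eps^{-2}(f(y+\eps)+f(y-\eps)-2f(y))$.

\subsection{Microscopic Hopf-Cole transform}

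Let $\mathsf r_k(x)$ be the total rate at which layer $k$ flips at $x$. Its deviation from the ASEP rate is measured by
$$
D_k:=(1-\mathsf r_k)\mathbf 1_{\si_k=1}+(\mathsf r_k-t)\mathbf 1_{\si_k=-1}.
$$
Note that $D_1=0$. Put $\hat u_k(x)=t^{-1/2}u_k^\eps(T,\eps(x-1))$, which is constant on fibers at $x$. A flip changes $u_k^\eps(T,\eps x)$ by $-\si_k\delta\hat u_k$. Checking peaks, slopes and valleys separately, as in \cite{BG}, we find that
\begin{equation}
\label{eq:HC}
du_k^\eps(T,\eps x)=\bigl(\tfrac12\Delta_\eps u_k^\eps+\NN\delta\,\hat u_kD_k\bigr)dT+d(\text{martingale}).
\end{equation}
Let $\E_x$ denote the conditional expectation given the first $k$ layers except for the values $H_1(x),\dots,H_{k-1}(x)$. By Lemma \ref{lem:fiber} it is the average over $\si_1,\dots,\si_{k-1}$ with the weights $w$. Put $X:=\max_{j<k}X_j(x)$.

\begin{lemma}
\label{lem:drift}
If $k\ge2$ and $X\le1/2$, then $|D_k|\le C\delta$ and
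$$
\bigl|\E_xD_k+\tfrac12\delta X_{k-1}\si_{k-1}^2\si_k^2\bigr|\le C\delta X(X+\delta).
$$
\end{lemma}

\begin{proof}
For $c\ge0$ let $F_j(c)$ be the rate of rings at $x$ which result in $c_j\le c$. Let $F_j(-1)$ be the rate at which layer $j+1$ would flip if it were a valley. Then $\mathsf r_k=F_{k-1}(0)$ at a peak, and $\mathsf r_k=F_{k-1}(-1)$ at a valley. We have $F_0(c)=1+\delta c$ for all $c\ge-1$. Rules (R1)--(R3) give the linear recursion
$$
F_j(c)=F_{j-1}(c+\si_j)\quad(c\ge0),\qquad
F_j(-1)=\begin{cases}
tF_{j-1}(0),&\si_j=0,\\
F_{j-1}(-1),&\si_j=-1,\\
\frac{t(1-X_j)}{1-tX_j}F_{j-1}(0),&\si_j=1.
\end{cases}
$$
For $t=1$ all $F_j$ equal $1$. So $D_k/\delta$ and $\E_xD_k/\delta$ are smooth functions of $(t,X_1,\dots,X_{k-1})$ on $[\frac12,1]\times[0,\frac12]^{k-1}$. This proves the first bound. By Taylor's formula, for the second bound it is enough to compute $\E_xD_k$ when at most one $X_j$ is nonzero.

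If all $X_j$ vanish, the signs are independent and uniform. A slope maps $F_0$ to $F_0$, and so does the average of a peak and a valley. Hence $\E_xD_k=0$.

Now suppose that only $X_j$ is nonzero. It has no effect unless $\si_j\si_{j+1}\ne0$, which we assume. The average over the first $j-1$ layers again gives $F_0$. If $j<k-1$, then $F_{j+1}(c)=1+\delta(c+\si_j+\si_{j+1})$ for $c\ge1$, and the other two values are as follows, with $\mathsf p=t(1-X_j)/(1-tX_j)$:
$$
\begin{array}{c|cccc}
(\si_j,\si_{j+1})&(1,1)&(-1,-1)&(-1,1)&(1,-1)\\\hline
w_j&1&1&1-X_j&1-tX_j\\
F_{j+1}(0)&1+2\delta&t&1&\mathsf p\\
F_{j+1}(-1)&t(1+\delta)&t&t^2&\mathsf p
\end{array}
$$
The weighted average of $F_{j+1}$ is exactly $F_0$, so again $\E_xD_k=0$. If $j=k-1$, then
$$
\E_x\mathsf r_k=\frac{1+\delta+t(1-X_j)}{2-X_j}=1+\frac{\delta X_j}{2-X_j}
\qquad\text{or}\qquad
\E_x\mathsf r_k=\frac{t+t(1-X_j)}{2-tX_j}=t-\frac{t\delta X_j}{2-tX_j},
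$$
according to whether $\si_k=1$ or $\si_k=-1$. In both cases $\E_xD_k$ equals $-\frac12\delta X_{k-1}$ up to the stated error.
\end{proof}

\subsection{Replacement of the drift}

For a function $f$ of the first $k$ layers, let $\Gamma_xf$ be the sum, over all transitions at $x$, of the rate times the squared change of $f$. The transitions with rates of order $1$ flip all layers at once. Mixing on a fiber comes from the slower transitions.

\begin{lemma}
\label{lem:poincare}
Let $\pi$ be the law of the first $k$ layers at any time, conditioned on a fiber at $x$ with $X\le1/2$. Then $\operatorname{Var}_\pi f\le C\delta^{-1}\E_\pi\Gamma_xf$.
\end{lemma}

\begin{proof}
Delete the slopes, and view the elements of the fiber as words of length $n\le k$ in the letters $+$ and $-$. The weights $w$ are bounded below. By Lemma \ref{lem:fiber}, every word ending in $+$ has probability at least $c$. So it is enough to show that the transitions of rate at least $c\delta$ which start from such words form a connected undirected graph on all words.

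A ring of clock $0$ flips all letters with probability at least $c$. Hence each word is connected to its negative. Clock $a$, $0<a<n$, has rate $\delta$ and takes $+^n$ to $+^a-^{n-a}$. So all words with at most two runs are connected.

A word which ends in $+$ and has at least three runs has the form $\omega-^a+^b$, where $\omega$ ends in $+$ and $a,b\ge1$. At rate at least $c\delta$, clock $0$ rings, all of $\omega$ flips, and the next letter stays. The carry then rises to $a$, and the resulting word is $\bar\omega-^a+^{\min(a,b)}-^{\max(b-a,0)}$, where $\bar\omega$ is the negative of $\omega$. If $b\le a$, this word has fewer runs. If $b>a$, it has the same number of runs and a shorter last run. Induction completes the proof.
\end{proof}

Fix $0<T_0<T_1$ and $R$. Let $\mathcal G_x$ be the event that $X\le1/2$ and $\hat u_k(x)\le\eps^{-1/10}$. For $\varphi$ supported in $[-R,R]$ put
$$
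\mathcal E_k(T,\varphi):=\int_{T_0}^TV_s\,ds,\qquad V:=\eps\sum_x\varphi(\eps x)\,\NN\delta\,\hat u_k\,(D_k-\E_xD_k)\mathbf 1_{\mathcal G_x}.
$$

\begin{proposition}
\label{prop:KV}
We have $\bigl\|\sup_{T_0\le T\le T_1}|\mathcal E_k(T,\varphi)|\bigr\|_{L^2}\le C\eps^{1/7}\|\varphi\|_\infty$.
\end{proposition}

\begin{proof}
Assume that $\|\varphi\|_\infty=1$, and put $\Gamma=\NN\sum_x\Gamma_x$. The $x$-th term of $V$ is bounded by $C\eps^{-1/10}$ and has mean zero on every fiber at $x$. There are at most $C/\eps$ terms. By Lemma \ref{lem:poincare} and the Cauchy-Schwarz inequality, at every time and for every bounded $f$,
\begin{equation}
\label{eq:H-1}
|\E[Vf]|\le C\eps^{-1/10}\delta^{-1/2}\eps^{-1/2}\NN^{-1/2}(\E\Gamma f)^{1/2}\le C\eps^{3/20}(\E\Gamma f)^{1/2}.
\end{equation}
Fix $T<T'$ and let $J=\int_T^{T'}V_s\,ds$. Let $f_s$ be the conditional expectation of $\int_s^{T'}V$ given the first $k$ layers at time $s$. By the Markov property,
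$$
\E J^2=2\int_T^{T'}\E[V_sf_s]\,ds .
$$
On the other hand, $\int_T^sV+f_s$ is a martingale with terminal value $J$, and its jumps are those of $f_s$. Hence $\int_T^{T'}\E\Gamma f_s\,ds\le\E J^2$. Together with \eqref{eq:H-1} this gives $\E J^2\le C\eps^{3/10}(T'-T)$.

Split $[T_0,T_1]$ into $2^m$ equal intervals. The largest increment of $\mathcal E_k$ over one of them has $L^2$ norm at most $C\eps^{3/20}$. Sum this over $m\le2\log_2(1/\eps)$, and use $|V|\le C\eps^{-11/10}$ inside the smallest intervals. We obtain the bound $C\eps^{3/20}\log(1/\eps)\le C\eps^{1/7}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:spde} and \ref{thm:main}}

We prove by induction on $k$ that $(u_1^\eps,\dots,u_k^\eps)$ converges in law, locally uniformly, to a narrow wedge solution of the first $k$ equations. In view of Theorem \ref{thm:fixed} and Proposition \ref{prop:unique}, this proves both theorems. The case $k=1$ is (K1). Let $k\ge2$.

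\smallskip
\emph{Step 1: Localization.} Fix $L\ge4$ and a smooth $\phi\ge0$ of integral $1$ supported in $[-\frac12,\frac12]$. For an integer $M\ge1$ let $\theta_M^\eps$ be the first time $T\ge T_0$ at which
\begin{equation}
\label{eq:exit}
\max_{z\in\{-L,0,L\}}\bigl|\log\langle u_k^\eps(T),\phi(\cdot-z)\rangle\bigr|\ge M,
\end{equation}
or $T_1$ if there is no such time before $T_1$. Let $R>L+1$ be arbitrary, and let $A^\eps(T)$ be as in Lemma \ref{lem:A}.

We claim that $\sup_{T\le T_1}A^\eps(T)\le\log^{2/3}(1/\eps)$ with probability tending to $1$. Half of this bound holds at all times in $\eps^4\Z$, by Lemma \ref{lem:A}. The total jump rate of the first $k$ layers in $[-R,R]$ is at most $C\eps^{-3}$. So with probability tending to $1$ there are at most four jumps between any two consecutive such times. A jump changes $A^\eps$ by at most $C\eps^{1/6}$, and the claim follows.

We stop the process when this bound fails. We also stop it when some $|h_j^\eps|$, $j<k$, exceeds a large constant on $[-R,R]$ after time $T_0$. By the claim and the induction hypothesis, the probability that either happens before $T_1$ can be made arbitrarily small. We suppress these two stopping times in the notation.

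For $T<\theta_M^\eps$, each interval $[z-\frac12,z+\frac12]$, $z\in\{-L,0,L\}$, contains a point where $|h_k^\eps|\le M+1$. Apply Lemma \ref{lem:three} to $s_k^\eps$ and $s_{k-1}^\eps$. We get
\begin{equation}
\label{eq:Y}
\sup_{[-R,R]}u_k^\eps(T,\cdot)+\|u_k^\eps(T,\cdot)\|_{C^{1/3}[-L+1,L-1]}\le Y(T):=Ce^{CA^\eps(T)} .
\end{equation}
All moments of $Y(T)$ are bounded uniformly in $T$ and $\eps$, and $Y\le\eps^{-o(1)}$ before stopping. By \eqref{eq:gap}, the events $\mathcal G_x$ hold throughout the window.

Let $\varphi\in C_c^\infty(-R,R)$. By \eqref{eq:HC}, \eqref{eq:gap} and Lemma \ref{lem:drift}, for $j\le k$ and $T\le\theta_M^\eps$,
\begin{multline}
\label{eq:weak}
\langle u_j^\eps(T)-u_j^\eps(T_0),\varphi\rangle=\int_{T_0}^T\Bigl(\tfrac12\langle u_j^\eps,\Delta_\eps\varphi\rangle-\Bigl\langle4\si_{j-1}^2\si_j^2\frac{(u_j^\eps)^2}{u_{j-1}^\eps}+O(\sqrt\eps\,Y^3),\varphi\Bigr\rangle\Bigr)ds\\
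+\mathcal M_j(T,\varphi)+\mathcal E_j(T,\varphi).
\end{multline}
Here $O(\cdot)$ denotes a deterministic bound, $\mathcal M_j$ is a martingale, and for $j=1$ the second bracket and $\mathcal E_j$ are absent. The jumps of $\mathcal M_j$ are at most $C\eps^{3/2}Y\|\varphi\|_\infty$. Two layers which are not slopes at $x$ flip together at rate $1+O(\delta)$, so
\begin{equation}
\label{eq:QV}
\frac d{dT}\bigl[\mathcal M_i(\cdot,\varphi),\mathcal M_j(\cdot,\psi)\bigr]_T=\bigl\langle2\si_i\si_ju_i^\eps u_j^\eps+O(\sqrt\eps\,Y^2),\varphi\psi\bigr\rangle,
\end{equation}
where the square bracket denotes predictable covariation.

\smallskip
\emph{Step 2: Limits of the stopped process.} The integrands in \eqref{eq:weak} and \eqref{eq:QV} have bounded moments, and $\mathcal E_j\to0$ by Proposition \ref{prop:KV}. So the processes $\langle u_k^\eps(\cdot\wedge\theta_M^\eps),\varphi\rangle$ are tight, with continuous limits. Take a subsequence along which they converge jointly for all $M$ and $\varphi$, together with the times $\theta_M^\eps$ and the first $k-1$ layers. Denote the limits of $u_k^\eps$ and $\theta_M^\eps$ by $u$ and $\theta_M$.

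At each fixed time $u_k^\eps$ is tight in $C(\R)$ by Theorem \ref{thm:fixed}. Hence, by \eqref{eq:Y} and dominated convergence in $T$, mollification in space at scale $\ell$ changes $u_k^\eps\mathbf 1_{T<\theta^\eps_M}$ by an amount which tends to $0$ in $L^2(d\PP\,dT\,dy)$, locally in $y$, as $\eps\to0$ and then $\ell\to0$. So $u$ is a function, and the convergence is strong in $L^2_{\mathrm{loc}}$.

By Lemma \ref{lem:mix} and dominated convergence, in the time integrals we may replace $4\si_{j-1}^2\si_j^2$ by $1$, and $2\si_i\si_j$ by $\mathbf 1_{i=j}$. Therefore, with $u_k=u$ and up to each time $\theta_M$, the expressions
\begin{equation}
\label{eq:MP}
\partial_Tu_j-\tfrac12\partial_y^2u_j+\mathbf 1_{j\ge2}\,u_j^2/u_{j-1},\qquad j\le k,
\end{equation}
are mutually orthogonal continuous local martingale measures with intensities $u_j^2\,dT\,dy$. On an enlarged probability space the last one can be written as $u\xi$ with a white noise $\xi$; see \cite{Wal} for the calculus of martingale measures. Thus Lemma \ref{lem:duhamel} applies with $U=u_{k-1}$ and $\theta=\lim\theta_M$.

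By Theorem \ref{thm:fixed}, $u(T_0,\cdot)$ is positive and continuous. Since the stopped limits are continuous in time, this implies $\theta>T_0$. By the same theorem, $u(s,\cdot)>0$ almost surely on $\{s<\theta\}$, for every rational $s>T_0$. Lemma \ref{lem:duhamel} shows that $u$ is continuous and positive on $(T_0,\theta]\times\R$. So the left-hand side of \eqref{eq:exit}, computed for $u$, is almost surely bounded on $[T_0,\theta]$. On the event $\{\theta_M^\eps<T_1\}$, the closed condition \eqref{eq:exit} holds for the stopped process at time $T_1$. Since the subsequence can be extracted from any sequence $\eps\to0$, we conclude that
\begin{equation}
\label{eq:noexit}
\lim_{M\to\infty}\limsup_{\eps\to0}\PP(\theta_M^\eps<T_1)=0 .
\end{equation}

\smallskip
\emph{Step 3: Uniform tightness.} Let $\ell=2^{-m}\ge\eps^{1/100}$. Consider the grid times $T_0+\ell^4\Z$. For $z\in\ell\Z$ with $|z|\le L-2$, let $\varphi_{\ell,z}$ be the multiple of $\phi((\cdot-z)/\ell)$ with $\langle1,\varphi_{\ell,z}\rangle=1$. With probability at least $1-C\ell$, the following hold before $\theta_M^\eps$.
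\begin{enumerate}[(i)]
\item At all grid times $Y\le\ell^{-1/12}$.
\item For all $z$ and all $T$ we have $|\mathcal E_k(T,\varphi_{\ell,z})|\le\ell$.
\item For all $z$, the remaining terms on the right of \eqref{eq:weak}, with $j=k$ and $\varphi=\varphi_{\ell,z}$, oscillate by at most $\ell$ between consecutive grid times.
\end{enumerate}
Here (i) follows from the moment bounds for $Y$, and (ii) from Proposition \ref{prop:KV}. For (iii), over a time interval of length $\ell^4$ the drift has $L^q$ norm at most $C_q\ell^2$. By \eqref{eq:QV} and the Burkholder-Rosenthal inequality, the martingale has $L^q$ norm at most $C_q\ell^{3/2}$. A union bound over $C\ell^{-5}$ intervals and points, with $q=12$, gives (iii).

By (i)--(iii) and \eqref{eq:Y}, the values of $u_k^\eps$ at consecutive grid times differ by at most $C\ell^{1/4}$, uniformly on $[-L+3,L-3]$. For the smallest admissible $\ell$, (i) holds at all times, so the same bound holds at the intermediate times. Sum over all scales below a fixed $\ell_0$. With probability at least $1-C\ell_0$, the oscillation of the stopped field over time intervals of length $\ell_0^4$ is at most $C\ell_0^{1/4}$. Together with \eqref{eq:noexit} and Theorem \ref{thm:fixed}, this shows that $u_k^\eps$ is tight for locally uniform convergence on $(0,\infty)\times\R$, with continuous limits.

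\smallskip
\emph{Step 4: Identification.} Let $(u_1,\dots,u_k)$ be a limit point. By Step 2 its components are positive, and the statement about \eqref{eq:MP} holds at all positive times. Dividing the $j$-th martingale measure by $u_j$ we obtain, by L\'evy's theorem, independent white noises $\xi_1,\dots,\xi_k$ for which \eqref{eq:spde} holds. By (K1), $u_1$ has the law of $\mathcal Z_1$. Since $\xi_1$ is a function of $u_1$, the field $u_1$ is the solution driven by $\xi_1$ and started from $\delta_0$.

It remains to check \eqref{eq:IC}. By Brownian scaling, the variance of the $m$-th term of the series $\mathcal Z_j(T,y)/p_T(y)^j$ is a constant times $T^{m/2}$, independent of $y$. The series converges in $L^2$ \cite{OW}, so it tends to $1$ in $L^2$ as $T\to0$, uniformly in $y$. Now \eqref{eq:IC} follows from Theorem \ref{thm:fixed} and \eqref{eq:KPZLE}, because $d_k(T)\to\infty$.

Thus every limit point is a narrow wedge solution. By Proposition \ref{prop:unique} all limit points have the same law, which completes the induction. \qed

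\end{document}
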